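\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\wh}{\widehat}

\title{Compactly generated simple groups that are locally free pro-$p$,\\ and their contraction groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\wh F$ be a free pro-$p$ group of finite rank at least two. We show that $\wh F$ is an open subgroup of a compactly generated, abstractly simple, locally compact group. This solves a problem of Barnea and Ershov. The group has infinite flat rank, and none of its non-trivial contraction groups is closed. It can be chosen so that one of its open subgroups maps onto any given simple complete Kac--Moody group that is locally a finitely generated pro-$p$ group. We also determine for which extension-closed varieties of finite groups the free groups of finite rank embed in this way.
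\end{abstract}

\section{Introduction}

Let $g$ be an element of a totally disconnected, locally compact group $G$. The elements which conjugation by $g$ drives to the identity form the \emph{contraction group}
\[
U_g:=\{x\in G\colon g^nxg^{-n}\to 1 \text{ as } n\to\infty\}.
\]
Contraction groups govern the scale function and the tidy subgroups of $G$ \cite{BW}. They are also a means of telling apart the members of the class $\cS$ of non-discrete, compactly generated, topologically simple, totally disconnected, locally compact groups.

In a simple algebraic group over a local field all contraction groups are closed. Baumgartner, Ramagge and R\'emy \cite{BRR} put forward complete Kac--Moody groups as a testing ground for the general theory. They proved that, in irreducible type that is neither spherical nor affine, no non-trivial contraction group is closed. These groups realize every positive integer as a flat rank \cite{BRW}. Yet they resemble algebraic groups locally: they have an open pro-$p$ subgroup \cite{RR}, which is often finitely generated \cite{CER}.

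How far from an algebraic group can a member of $\cS$ with such a subgroup be? Simplicity and compact generation together do restrict the local structure. A compact open subgroup of a group in $\cS$ is not soluble \cite{W07}. It has only finitely many isomorphism types of composition factors, so it is not a free profinite group \cite{CRW}. Barnea and Ershov asked about the extreme case that remains: can a group in $\cS$ have a free pro-$p$ group as a compact open subgroup? This is Problem~5.2 in the list of Caprace and Monod \cite{CM}. Our main result gives a positive answer and describes the contraction groups.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $p$ be a prime and $\wh F$ a free pro-$p$ group of finite rank at least $2$. Then $\wh F$ is an open subgroup of a compactly generated, abstractly simple, locally compact group $G$ with the following properties.
\begin{enumerate}
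\item An element of $G$ that normalizes a compact open subgroup has trivial contraction group.
\item The contraction group of every other element of $G$ is not closed.
\item The flat rank of $G$ is infinite. In particular, elements of the second kind exist.
\end{enumerate}
There are $2^{\aleph_0}$ pairwise non-isomorphic such groups $G$. If $H$ is any group in $\cS$ with a finitely generated open pro-$p$ subgroup, then $G$ can be chosen so that $H$ is a quotient of an open subgroup of $G$.
\end{theorem}

One may take for $H$ a simple complete Kac--Moody group of non-spherical, $2$-spherical type over a finite field of characteristic $p$ with more than three elements \cite{CER}. Thus these groups all have locally free covers inside groups of the class $\cS$. Note also that every finitely generated pro-$p$ group is a quotient of a compact open subgroup of the single group $G$.

The closest earlier work is that of Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW}. They showed that the commensurator of a free group with its pro-$p$ topology has a simple subgroup of index at most $2$. From it they obtained an abstractly simple group that contains $\wh F$ as an open subgroup, and also a family of groups in $\cS$. To our knowledge, the former group was not known to be compactly generated, and the latter groups were not known to be locally free. We take from their work the idea of generating a subgroup of the commensurator by special automorphism groups of subgroups of finite index. Our essential new result is that \emph{the group generated in this way is finitely generated}. For pro-$p$ groups the simplicity of its closure is in substance due to them. We include a proof, since we work in a more general setting.

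Uncountably many local isomorphism types in $\cS$ were recently obtained from groups acting on trees \cite{Cas}. Groups with Tits' independence property have compact open subgroups that split as direct products, so that method does not produce locally free groups.

We prove the Main Theorem for free pro-$\cC$ groups, where $\cC$ is any class of finite groups closed under subgroups, quotients and extensions. In this setting the answer is complete. A free pro-$\cC$ group of finite rank at least $2$ is open in a group of the class $\cS$ if and only if $\cC$ contains only finitely many simple groups; see Theorem~\ref{thm:strong}.

\section{Framework}\label{sec:frame}

Throughout, $\cC$ is a class of finite groups that is closed under subgroups, quotients and extensions and contains a non-trivial group. We fix a prime $p$ with $\ZZ/p\in\cC$, so that $\cC$ contains all finite $p$-groups. Let $F$ be a free group of finite rank $n\ge 2$ and let $\wh F\supseteq F$ be its pro-$\cC$ completion. The closure in $\wh F$ of a subgroup $A$ of $F$ is written $\wh A$. Generation of profinite groups is meant topologically.

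\begin{proposition}[free pro-$\cC$ groups]\label{prop:free}
Let $V$ be an open subgroup of $\wh F$.
\begin{enumerate}
\item The group $V$ is the pro-$\cC$ completion of $V\cap F$. It is free pro-$\cC$ of rank $1+[\wh F:V](n-1)$.
\item Every non-trivial, finitely generated, closed normal subgroup of $V$ is open.
\item The centralizer of $V$ in $\wh F$ is trivial, and $\wh F$ is torsion-free.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) and (2) see \cite[Sections 3.6 and 8.6]{RZ}. If $x\ne1$ centralizes $V$, then $\overline{\langle x\rangle}$ is normal in the open subgroup $\langle x,V\rangle$. It is therefore open by (2), which contradicts (1). Suppose that $x$ has prime order $q$. Choose an open normal subgroup $W$ with $x\notin W$. By (1), the quotient map $\langle x\rangle W\to\ZZ/q$ lifts to $\ZZ/q^2$. The image of $x$ under the lift has order $q^2$, which is absurd.
\end{proof}

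Let $\Comm(\wh F)$ be the group of germs at $1$ of continuous isomorphisms between open subgroups of $\wh F$; see \cite{BEW}. By Proposition~\ref{prop:free}(3), conjugation embeds $\wh F$ in $\Comm(\wh F)$. If $g$ is the germ of $\alpha\colon V\to V'$, then
\[
gxg^{-1}=\alpha(x)\qquad\text{for all } x\in V.
\]
Hence $\Comm(\wh F)$ has a unique group topology in which $\wh F$ is an open subgroup.

\begin{lemma}[normal subgroups are not discrete]\label{lem:meet}
Let $\wh F\le L\le\Comm(\wh F)$. A non-trivial normal subgroup $N$ of $L$ meets every open subgroup $V$ of $\wh F$ non-trivially.
\end{lemma}

\begin{proof}
Let $1\neq g\in N$. There are elements $x\in\wh F$ arbitrarily close to $1$ with $gxg^{-1}\ne x$. For $x$ close enough to $1$, the element $gxg^{-1}x^{-1}$ lies in $N\cap V$.
\end{proof}

Call a subgroup $A$ of $F$ \emph{admissible} if there is a \emph{chain}
\[
F=A_0\rhd A_1\rhd\dots\rhd A_k=A
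\]
whose factors are simple groups in $\cC$. By Proposition~\ref{prop:free}(1) and induction, $\wh A$ is then open in $\wh F$ and is the pro-$\cC$ completion of $A$. If $W$ is an open normal subgroup of $\wh A$, then every chain for $A$ extends to a chain for $W\cap F$.

Let $\SAut(A)$ be the group of automorphisms of $A$ that have determinant $1$ on the abelianization. It contains the inner automorphisms. An automorphism of an admissible group $A$ extends to $\wh A$, and so defines an element of $\Comm(\wh F)$, which we denote by the same symbol. If it preserves an admissible subgroup $B\le A$, then its restriction to $B$ defines the same element.

\begin{definition}\label{def:G}
Let $\Lambda\le\Comm(\wh F)$ be generated by the groups $\SAut(A)$ with $A$ admissible. Put $G:=\langle\wh F,\Lambda\rangle$.
\end{definition}

Thus $F\le\Lambda$, and $G$ is a totally disconnected, locally compact group with $\wh F$ as an open subgroup.

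\section{Geometric description of automorphisms of free groups}\label{sec:geo}

In this section $A$ is a free group with a finite basis $X$, where $|X|\ge2$. The members of $X$ are called \emph{letters}. Maps are composed from right to left.

\subsection{Transvections}

Let $b\in X^{\pm1}$ and let $u$ be a word that does not involve $b^{\pm1}$. We write $\rho(b,u)$ for the automorphism that sends $b$ to $bu$ and fixes the other letters. When $u$ is a letter, we call it a \emph{transvection}. We use three facts.

First, the finitely many transvections belonging to any one basis generate $\SAut(A)$. This is classical; see \cite{Ger}.

Second, if $|X|\ge3$, then all transvections, for all bases, are conjugate in $\SAut(A)$. Indeed, they are conjugate under a change of basis, and $\rho(b,c)$ commutes with the inversion of a third letter.

Third, suppose that $c$ is a letter other than $b^{\pm1}$ and that $u$ involves neither $b^{\pm1}$ nor $c^{\pm1}$. Then
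\begin{equation}\label{eq:comm}
\rho(b,c)^{-1}\,\rho(c,u)\,\rho(b,c)\,\rho(c,u)^{-1}=\rho(b,u).
\end{equation}
Indeed, the left side acts by $b\mapsto b\mapsto bc\mapsto bcu\mapsto bu$ and by $c\mapsto cu^{-1}\mapsto cu^{-1}\mapsto c\mapsto c$.

The next lemma is the usual argument with redundant generators; compare \cite{Gil}.

\begin{lemma}[standard bases]\label{lem:standard}
Let $S$ be a group of order at most $2^m$ with generators $s_1,\dots,s_m$, where $m\ge1$, and suppose that $|X|\ge 2m$. For every epimorphism $\varphi\colon A\to S$ there is a basis of $A$ on which $\varphi$ takes the values $s_1,\dots,s_m,1,\dots,1$. Consequently $\SAut(A)$ is transitive on the normal subgroups of $A$ with quotient isomorphic to $S$.
\end{lemma}

\begin{proof}
A strictly increasing chain of subgroups of $S$ has at most $m$ steps. So we can number the letters $b_1,b_2,\dots$ in such a way that $\varphi(b_1),\dots,\varphi(b_m)$ generate $S$. Multiply the remaining letters by words in $b_1,\dots,b_m$ so that $\varphi(b_{m+i})=s_i$ for $i\le m$ and $\varphi(b_j)=1$ for $j>2m$. Then multiply $b_1,\dots,b_m$ by words in $b_{m+1},\dots,b_{2m}$ so that they lie in the kernel, and reorder.

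Given two epimorphisms, the automorphism that takes one such basis to the other takes one kernel to the other. Inverting the last member of one basis, if necessary, makes its determinant $1$.
\end{proof}

\subsection{Slides in covering graphs}

Let $B$ be a normal subgroup of finite index in $A$. Let $Y(B)$ be the graph with vertex set $A/B$ that has, for each vertex $v$ and each letter $x$, an edge labelled $x$ from $v$ to $vx$. Reading labels identifies $\pi_1(Y(B),1)$ with $B$.

Choose a spanning tree and let $t_v\in A$ be the word read along the tree from $1$ to $v$. For an oriented edge $e$ from $v$ to $w$ outside the tree, which reads $x^{\pm1}$, put $b_e:=t_vx^{\pm1}t_w^{-1}$. Reversing $e$ inverts $b_e$. The positively oriented edges outside the tree give the \emph{Schreier basis} of $B$. A letter $y\in X\cap B$ labels a loop $y_v$ at every vertex $v$. Such a letter occurs in none of the words $t_v$.

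A \emph{substitution} on $Y(B)$ replaces each edge by a path with the same endpoints. It induces an endomorphism of $B$. Let $B'\le B$ be another normal subgroup of finite index in $A$. A substitution on $Y(B')$ \emph{covers} a substitution on $Y(B)$ if the covering map $Y(B')\to Y(B)$ intertwines them. The endomorphism induced on $B'$ is then the restriction of the one induced on $B$.

Let $e$ be an oriented edge, and let $\ell$ be a closed path at the terminal vertex of $e$ that does not cross $e$ in either direction. The \emph{slide} $e\mapsto e\ell$ is the substitution that replaces $e$ by $e\ell$ and fixes all other edges. Its inverse is $e\mapsto e\ell^{-1}$, and it acts unipotently on $1$-chains. Hence it induces an element of $\SAut(B)$. If $e$ lies outside the tree and ends at $v$, and $\ell$ reads $u$, then this element is $\rho(b_e,t_vut_v^{-1})$.

\begin{lemma}[restriction of a transvection]\label{lem:restrict}
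Let $\rho(b,c)$ be a transvection of $A$, and let $B$ be a normal subgroup of finite index that contains $c$. Then $\rho(b,c)$ restricts to an element of $\SAut(B)$.
\end{lemma}

\begin{proof}
The transvection is a slide on the one-vertex graph $Y(A)$. It is covered by the product of the slides $e\mapsto ec_v$ on $Y(B)$, where $e$ runs over the edges that read $b$ and $v$ is the terminal vertex of $e$.
\end{proof}

\section{Outline of the proof of the Main Theorem}

We show that the group $G$ of Definition~\ref{def:G} has the required properties, in three steps.

\begin{enumerate}
\item We prove that $\Lambda$ is finitely generated. Let $A_1$ and $A_2$ be normal subgroups of finite index in $A$. Arrange the vertices of $Y(A_1\cap A_2)$ in rows and columns according to their images in $A/A_1$ and $A/A_2$. A slide on $Y(A_1)$ acts simultaneously along a row, and a slide on $Y(A_2)$ along a column. A suitable commutator of the two acts only where the row meets the column. In this way all of $\SAut(A_1\cap A_2)$ is obtained from automorphisms of larger subgroups. Lemma~\ref{lem:standard} puts the last two steps of any long chain into this position.

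The computation is a version of the relation $[e_{12}(r),e_{23}(s)]=e_{13}(rs)$ between elementary matrices, with indicator functions for $r$ and $s$. The same device is used to multiply in \cite{BC}.

\item We prove that $G$ is simple. A non-trivial normal subgroup contains an element that acts on some covering graph as a non-trivial deck transformation. Two commutators turn this element into a transvection.

\item We determine the contraction groups. If a non-trivial contraction group were closed, then arbitrarily small tidy subgroups would have non-trivial normal subgroups with boundedly many generators. This is impossible in $\wh F$. Substitutions that involve disjoint sets of letters commute, and they provide flat subgroups of every rank.
\end{enumerate}

The last two assertions of the Main Theorem are proved in Section~\ref{sec:quot}, by adjoining finitely many further commensurations to $G$.

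\section{Proof of the Main Theorem}

\begin{theorem}[strong version of the Main Theorem]\label{thm:strong}
The group $\wh F$ is an open subgroup of a group in $\cS$ if and only if $\cC$ contains only finitely many simple groups up to isomorphism. In that case the following hold.
\begin{enumerate}
\item The group $\Lambda$ is finitely generated, and so $G$ is compactly generated.
\item The group $G$ is abstractly simple.
\item If $g\in G$ normalizes a compact open subgroup, then $U_g$ is trivial. Otherwise $U_g$ is not closed.
\item The flat rank of $G$ is infinite.
\end{enumerate}
\end{theorem}

The necessity of the condition is known \cite{CRW}, and we recall the reason. A group in $\cS$ with $\wh F$ as an open subgroup acts faithfully on a connected graph of finite valency $d$ with $\wh F$ as a vertex stabilizer. The fixators of the balls about that vertex form a base of identity neighbourhoods, and their successive quotients embed in powers of the symmetric group of degree $d$. So a simple quotient of an open subgroup of $\wh F$ has order at most $d!$. By Proposition~\ref{prop:free}(1), every group in $\cC$ is a quotient of an open subgroup of $\wh F$.

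For the rest of the paper we assume that every simple group in $\cC$ has order at most $2^m$. An admissible subgroup is called \emph{large} if its rank is at least $2m+3$.

\subsection{Finite generation}

\begin{lemma}[rows and columns]\label{lem:key}
Let $A$ be admissible with basis $X$, and let $A_1,A_2$ be normal subgroups of $A$ with quotients in $\cC$. Suppose that $B:=A_1\cap A_2$ contains three letters of $X$. Then, inside $\Comm(\wh F)$,
\[
\SAut(B)\le\Delta:=\langle\SAut(A),\SAut(A_1),\SAut(A_2)\rangle .
\]
\end{lemma}

\begin{proof}
Fix three letters in $B$ and call them \emph{spare}. The fibres of $A/B\to A/A_1$ are called \emph{rows}, and those of $A/B\to A/A_2$ \emph{columns}. A row and a column have at most one vertex in common. We say that a substitution on $Y(B)$ lies in $\Delta$ if it induces an automorphism of $B$ whose germ lies in $\Delta$.

\smallskip
\emph{Claim 1. Let $e$ be an oriented edge of $Y(B)$ ending at $v$, and let $y$ be a spare letter other than the label of $e$. Then the slide $e\mapsto ey_v$ lies in $\Delta$.}

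Choose a spare letter $z$ different from $y$ and from the label of $e$. For each vertex $w$ in the row of $v$, let $e_w$ be the oriented edge that ends at $w$ and reads the same as $e$. These are exactly the lifts of the image of $e$ in $Y(A_1)$. Define two substitutions, each fixing the edges not listed:
\[
\alpha\colon e_w\mapsto e_wz_w\quad(w\text{ in the row of }v),\qquad
\beta\colon z_w\mapsto z_wy_w\quad(w\text{ in the column of }v).
\]
Then $\alpha$ covers a slide on $Y(A_1)$ and $\beta$ covers a slide on $Y(A_2)$, so both lie in $\Delta$. The commutator $\alpha^{-1}\beta\alpha\beta^{-1}$ fixes all edges other than the $e_w$. As in \eqref{eq:comm}, it sends $e_w$ to $e_wy_w$ if $w$ lies in the column of $v$, and it fixes $e_w$ otherwise. The first case occurs only for $w=v$. This proves the claim.

\smallskip
\emph{Claim 2. Let $y,z$ be distinct spare letters, and let $u\in B$ be a word that involves neither. Write $u_w$ for the path that reads $u$ from the vertex $w$. Then for every vertex $v$ the slide $y_v\mapsto y_vu_v$ lies in $\Delta$.}

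Each $u_w$ is closed, because $B$ is normal in $A$. The slide $\alpha\colon y_v\mapsto y_vz_v$ lies in $\Delta$ by Claim~1. Let $\beta$ be the substitution $z_w\mapsto z_wu_w$, performed at all vertices $w$. It covers $\rho(z,u)\in\SAut(A)$, so it lies in $\Delta$. As in \eqref{eq:comm}, the commutator $\alpha^{-1}\beta\alpha\beta^{-1}$ is the required slide.

\smallskip
Now let $\rho(b_e,b_f)$ be any transvection for the Schreier basis of $B$. Let $v$ be the terminal vertex of $e$. Choose a spare letter $y$ that labels neither $e$ nor $f$, and let $c=t_vyt_v^{-1}$ be the basis element of the loop $y_v$. Claim~1 gives $\rho(b_e,c)\in\Delta$.

The only spare letter that can occur in $u:=t_v^{-1}b_ft_v$ is the label of $f$. So $u$ avoids $y$ and at least one other spare letter, and Claim~2 gives $\rho(c,b_f)\in\Delta$. By \eqref{eq:comm}, we obtain $\rho(b_e,b_f)\in\Delta$. These transvections generate $\SAut(B)$.
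\end{proof}

\begin{proposition}[finite generation]\label{prop:fg}
The group $\Lambda$ is finitely generated.
\end{proposition}

\begin{proof}
Let $\Lambda_k$ be generated by the groups $\SAut(A)$, where $A$ has a chain of length at most $k$. There are finitely many such $A$, since their index is at most $2^{mk}$. So $\Lambda_k$ is finitely generated. It suffices to show that $\Lambda_{k+2}=\Lambda_{k+1}$ whenever $2^k\ge 2m+3$.

Consider a chain of length $k+2$ that ends with $A\rhd A_1\rhd B$. The groups $A$ and $A_1$ are large. By Lemma~\ref{lem:standard}, $A$ has a basis $b_1,b_2,\dots$ with $b_j\in A_1$ for all $j>m$. Define $\varphi\colon A\to A_1/B$ by sending $b_{m+1},\dots,b_{2m}$ to a generating tuple and all other letters to $1$. Put $A_2:=\ker\varphi$. Then $A_2$ has a chain of length $k+1$, and $A_1\cap A_2$ contains $b_{2m+1},b_{2m+2},b_{2m+3}$. Lemma~\ref{lem:key} gives
\[
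\SAut(A_1\cap A_2)\le\Lambda_{k+1}.
\]
Since $b_{m+1},\dots,b_{2m}\in A_1$, the restriction of $\varphi$ to $A_1$ is onto. Hence $A_1/(A_1\cap A_2)\cong A_1/B$. By Lemma~\ref{lem:standard} there is $\alpha\in\SAut(A_1)$ with $\alpha(A_1\cap A_2)=B$. Therefore
\[
\SAut(B)=\alpha\SAut(A_1\cap A_2)\alpha^{-1}\le\Lambda_{k+1}. \qedhere
\]
\end{proof}

\subsection{Simplicity}

\begin{lemma}[large subgroups suffice]\label{lem:large}
The group $\Lambda$ is generated by the groups $\SAut(B)$ with $B$ large. It is perfect.
\end{lemma}

\begin{proof}
Let $\rho(b,c)$ be a transvection of an admissible group $A$. Let $B$ be the kernel of the map $A\to\ZZ/p^k$ that sends $b$ to $1$ and the other letters to $0$. It is large if $k$ is large enough, and $\rho(b,c)\in\SAut(B)$ by Lemma~\ref{lem:restrict}. For large $B$ the group $\SAut(B)$ is perfect by \eqref{eq:comm}.
\end{proof}

\begin{lemma}[from a deck transformation to a transvection]\label{lem:deck}
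Let $A$ be large and let $B\lhd A$ have a simple quotient $A/B$ in $\cC$. If a closed normal subgroup $N$ of $G$ meets $\wh A\smallsetminus\wh B$, then $N$ contains $\wh B$ and $\SAut(B)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:standard}, we may choose a basis of $A$ with three letters $x,y,z$ in $B$. Put $P:=\langle\wh A,\SAut(B)\rangle$. This group normalizes $\wh B$, so $M:=(N\cap P)\wh B$ is normal in $P$. By hypothesis, $M$ contains $t_v$ for some vertex $v\neq1$ of $Y(B)$.

Let $\alpha_w\in\SAut(B)$ be induced by the slide $x_w\mapsto x_wy_w$. Conjugation by $t_v$ translates a closed path at $1$ to a closed path at $v$, and then joins it to $1$ along the tree. Since $\alpha_v$ fixes the edges of the tree, it follows that $t_v\alpha_1t_v^{-1}=\alpha_v$. Hence $\theta:=\alpha_1\alpha_v^{-1}$ lies in $M$.

Let $\beta$ be induced by the slide $y_1\mapsto y_1z_1$. Both $\alpha_1$ and $\beta$ commute with $\alpha_v$. So $M$ contains
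\[
\theta^{-1}\beta\theta\beta^{-1}=\alpha_1^{-1}\beta\alpha_1\beta^{-1},
\]
which is a transvection of $B$ by \eqref{eq:comm}. All transvections of $B$ are conjugate in $\SAut(B)$, and therefore $\SAut(B)\le M$.

It follows that $\SAut(B)$ acts on $\wh B/(N\cap\wh B)$ by inner automorphisms. Suppose that this quotient is non-trivial. Then it maps onto a simple group $S\in\cC$, and $\SAut(B)$ preserves the kernel of the resulting epimorphism $B\to S$. By Lemma~\ref{lem:standard}, some basis of $B$ has a member $b$ in the kernel and a member $c$ outside it. But then $\rho(b,c)$ does not preserve the kernel. This contradiction shows that $\wh B\le N$, and hence $\SAut(B)\le M\le N$.
\end{proof}

\begin{proposition}[topological simplicity]\label{prop:top}
The group $G$ is topologically simple.
\end{proposition}

\begin{proof}
Let $N$ be a non-trivial closed normal subgroup, and fix a large subgroup $E$. By Lemma~\ref{lem:meet} there is $1\ne x\in N\cap\wh E$. Extend a chain for $E$ until the closure of the last term omits $x$. Applying Lemma~\ref{lem:deck} at the step where $x$ is lost, we find a large subgroup $B$ with $\wh B\le N$.

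Let $A$ be any large subgroup. Choose an admissible normal subgroup $D$ of $F$ that is contained in $A$ and properly contained in $B$. Extend a chain for $B$ to one for $D$. The closure of its penultimate term lies in $N$, so Lemma~\ref{lem:deck} gives $\SAut(D)\le N$.

Next extend a chain for $A$ to one for $D$, and work upwards from $D$ to $A$. Let $C\rhd C'$ be consecutive terms with $\SAut(C')\le N$. By Lemma~\ref{lem:standard}, some basis of $C$ has a member in $C'$. By Lemma~\ref{lem:restrict}, the group $N$ contains a transvection of $C$, and therefore all of $\SAut(C)$. We arrive at $\SAut(A)\le N$.

Lemma~\ref{lem:large} now gives $\Lambda\le N$. In particular $F\le N$. Since $N$ is closed, $N=G$.
\end{proof}

To pass to abstract simplicity we use two theorems of Nikolov and Segal about a finitely generated profinite group $K$. First, the abstract commutator subgroup $[K,K]$ is closed \cite{NS1}. Second, let $K_0$ be the intersection of the open normal subgroups with almost simple quotient. Then an abstract normal subgroup $D$ with $D[K,K]=DK_0=K$ is equal to $K$ \cite[Corollary 1.8]{NS2}. For pro-$p$ groups both facts are elementary, because $[K,K]=[x_1,K]\cdots[x_d,K]$ for any generators $x_1,\dots,x_d$.

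\begin{proposition}[abstract simplicity]\label{prop:abs}
The group $G$ is abstractly simple.
\end{proposition}

\begin{proof}
Put $K:=\wh F$. We first check that $G$ is perfect. The group $K/[K,K]$ is the product of the images of the groups $\overline{\langle c\rangle}$, where $c$ runs over a basis of $F$. Let $b$ be another member of that basis. As $x$ runs over $\overline{\langle b\rangle}$, the commutators $\rho(b,c)(x)\,x^{-1}$ cover the image of $\overline{\langle c\rangle}$. Hence $K\le[G,G]$. Also $\Lambda\le[G,G]$ by Lemma~\ref{lem:large}.

Let $N$ be a non-trivial normal subgroup of $G$. It is dense by Proposition~\ref{prop:top}. So $D:=N\cap K$ is dense in $K$, and $G/N\cong K/D$. This quotient is perfect, whence $D[K,K]=K$. The class $\cC$ contains only finitely many almost simple groups, so $K_0$ is open and $DK_0=K$. We conclude that $D=K$ and $N=G$.
\end{proof}

\subsection{Contraction groups and flat rank}

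We use the following results on an element $g$ of a metrizable, totally disconnected, locally compact group. For a compact open subgroup $V$, put
\[
V_\pm:=\bigcap_{k\ge0}g^{\pm k}Vg^{\mp k},\qquad V_0:=V_+\cap V_-.
\]
\begin{itemize}
\item[(a)] We have $V_-\subseteq U_gV_0$ and $V_+\subseteq U_{g^{-1}}V_0$ \cite[Proposition 3.16]{BW}.
\item[(b)] If $U_g$ is closed, then so is $U_{g^{-1}}$, and $g$ has arbitrarily small tidy subgroups \cite[Theorem 3.32]{BW}. A tidy subgroup satisfies $V=V_+V_-$.
\item[(c)] A closed, torsion-free contraction group is a direct product of finitely many $q$-adic Lie groups, for various primes $q$ \cite[Theorem B]{GW}. Hence each of its compact subgroups has finite rank: there is a bound on the number of generators of all closed subgroups of that compact subgroup.
\end{itemize}

\begin{proposition}[dichotomy for contraction groups]\label{prop:con}
Let $L$ be any topological group with $\wh F$ as an open subgroup, and let $g\in L$. If $g$ normalizes a compact open subgroup, then it normalizes arbitrarily small ones, and $U_g$ is trivial. Otherwise $U_g$ is not closed.
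\end{proposition}

\begin{proof}
Every compact open subgroup of $L$ is finitely generated, so it has arbitrarily small characteristic open subgroups. Every open subgroup normalized by $g$ contains $U_g$. This proves the first assertion.

Suppose now that $U_g$ is closed. Every element of $U_g$ or $U_{g^{-1}}$ has a conjugate in $\wh F$, so both groups are torsion-free. By (b) and (c), there is $d$ such that every closed subgroup of $\wh F\cap U_g$ or of $\wh F\cap U_{g^{-1}}$ is generated by $d$ elements. By (b), there is a tidy subgroup $V\le\wh F$ of index at least $2d$.

Let $R$ be the closed subgroup generated by $V\cap U_g$ and $V\cap U_{g^{-1}}$. It is generated by $2d$ elements. The compact group $V_0$ is normalized by $g$, so it normalizes $U_g$ and $U_{g^{-1}}$, and hence $R$. By (a), we have $V=V_+V_-=RV_0$. Thus $R$ is normal in $V$.

If $R$ were non-trivial, it would be open by Proposition~\ref{prop:free}(2). By Proposition~\ref{prop:free}(1) its rank would then exceed $2d$. So $R$ is trivial, and $V=V_0$ is normalized by $g$.
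\end{proof}

A subgroup is \emph{flat} if its elements have a common tidy subgroup. Its flat rank is the rank of its quotient by the subgroup of elements that normalize a compact open subgroup; this quotient is free abelian. Finitely generated abelian subgroups are flat \cite{W04}. The \emph{flat rank} of $G$ is the supremum of the flat ranks of its flat subgroups. The next proposition therefore completes the proof of Theorem~\ref{thm:strong}.

\begin{proposition}[flat subgroups of every rank]\label{prop:flat}
For every $k$, the group $\Lambda$ contains a copy of $\ZZ^k$ in which no non-trivial element normalizes a compact open subgroup of $\Comm(\wh F)$.
\end{proposition}

\begin{proof}
Take an admissible group $A$ with a basis that contains distinct letters $x_1,y_1,\dots,x_k,y_k$. Let $A_i$ consist of the words in which the exponent sum of $x_i$ is divisible by $p$. A Schreier basis, slightly modified, shows that $A_i$ is free on
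\[
x_i^p,\qquad y_i,\qquad x_i^jy_ix_i^{-j}y_i^{-1}\ \ (0<j<p),\qquad x_i^jbx_i^{-j}\ \ (0\le j<p),
\]
where $b$ runs over the letters other than $x_i$ and $y_i$. Define $\sigma_i\in\SAut(A)$ and $\tau_i\in\SAut(A_i)$ by
\[
\sigma_i\colon x_i\mapsto y_i,\ y_i\mapsto x_i^{-1},\qquad\qquad
\tau_i\colon x_i^p\mapsto y_i^{-1},\ y_i\mapsto x_i^p,
\]
with all other basis elements fixed. Put $g_i:=\sigma_i\tau_i$.

The automorphisms $\sigma_i$ and $\tau_i$ are induced by substitutions on $Y(A)$ and $Y(A_i)$ respectively. These replace each edge labelled $x_i$ or $y_i$ by a path with only these two labels, and they fix all other edges. Let $i\neq j$. Take one of these substitutions with index $i$, on $Y(C)$ say, and one with index $j$, on $Y(C')$. The vertex set of $Y(C\cap C')$ is $A/C\times A/C'$. Edges labelled $x_i$ or $y_i$ leave the second coordinate unchanged, and edges labelled $x_j$ or $y_j$ leave the first unchanged. So both substitutions are covered by substitutions on $Y(C\cap C')$. These act within disjoint sets of edges, and hence they commute. Thus $g_i$ commutes with $g_j$.

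Let $\pi\colon\wh A\to\ZZ_p^{2k}$ send the letters $x_i,y_i$ to the standard basis vectors $e_i,f_i$, and the other letters to $0$. It intertwines $\sigma_i$ with the linear map $e_i\mapsto f_i$, $f_i\mapsto-e_i$ of $\QQ_p^{2k}$. On $\wh A_i$ it intertwines $\tau_i$ with $e_i\mapsto-p^{-1}f_i$, $f_i\mapsto pe_i$. Both linear maps fix the other basis vectors. For $g=g_1^{n_1}\cdots g_k^{n_k}$ and all $x$ near $1$, we therefore have
\[
\pi(gxg^{-1})=T\pi(x),\qquad\text{where } Te_i=p^{-n_i}e_i\text{ and } Tf_i=p^{n_i}f_i.
\]
If $g$ normalizes a compact open subgroup, then by Proposition~\ref{prop:con} it normalizes one, $W$ say, on which this formula holds. Then $T$ preserves the lattice $\pi(W)$, which forces $n_1=\dots=n_k=0$.
\end{proof}

\section{The case of a prescribed quotient}\label{sec:quot}

Let $A$ be admissible with basis $X$, and let $b,y$ be distinct letters. For $u$ in the closed subgroup generated by $X\smallsetminus\{b,y\}$, the rule $b\mapsto bu$ defines an automorphism $\rho(b,u)$ of $\wh A$. We call it a \emph{profinite transvection}. Formula \eqref{eq:comm} holds for such $u$, by the same computation.

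\begin{lemma}[adjoining profinite transvections]\label{lem:adjoin}
Every finite set of profinite transvections lies in a compactly generated, abstractly simple group $G^*$ with $G\le G^*\le\Comm(\wh F)$. Statements (3) and (4) of Theorem~\ref{thm:strong} hold for $G^*$.
\end{lemma}

\begin{proof}
For each given $\rho(b,u)$, with $y$ as above, adjoin both $\rho(b,u)$ and $\rho(y,u)$ to $G$. By \eqref{eq:comm}, each of the two is a commutator of the other with an element of $\Lambda$. Hence $G$ normally generates the resulting group $G^*$. By Lemma~\ref{lem:meet} and Proposition~\ref{prop:abs}, every non-trivial normal subgroup of $G^*$ contains $G$. So $G^*$ is simple. The last assertion follows from Propositions~\ref{prop:con} and~\ref{prop:flat}.
\end{proof}

\begin{proposition}[locally free covers]\label{prop:cover}
Let $H\in\cS$ have a finitely generated open pro-$\cC$ subgroup. Then, for a suitable group $G^*$ as in Lemma~\ref{lem:adjoin}, there is a continuous open homomorphism from an open subgroup of $G^*$ onto $H$.
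\end{proposition}

\begin{proof}
The conjugates of the given open subgroup generate $H$. By compact generation, finitely many of them do, say $P_1,\dots,P_s$. Put $Q:=\bigcap_i P_i$, and let $Q_i$ be the normal core of $Q$ in $P_i$. Then $H$ is generated by $Q$ and a finite subset $\Sigma$ of $\bigcup_iP_i$.

Let $Q$ be generated by $d$ elements, and choose an admissible group $A$ of rank at least $2d+1$. Define an epimorphism $\pi\colon\wh A\to Q$ by sending $d$ letters to these generators and the other letters to $1$.

Fix $h\in\Sigma$, say $h\in P_i$. Put $B:=A\cap\pi^{-1}(Q_i)$ and $j:=[Q:Q_i]$. Then $B$ is admissible and normal in $A$, and $\pi(\wh B)=Q_i$. In a Schreier basis of $B$, the first $d$ letters contribute $r=j(d-1)+1$ elements $b_1,\dots,b_r$. The other basis elements lie in $\ker\pi$, and there are at least $j(d+1)\ge r+1$ of them. Call $r+1$ of these $c_1,\dots,c_r,y$. The tuple $\mathbf q=(\pi(b_1),\dots,\pi(b_r))$ generates $Q_i$, and so does $\mathbf q'=h\mathbf qh^{-1}$.

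Precomposing a homomorphism $\psi$ with $\rho(b,u)$ multiplies its value at $b$ by $\psi(u)$, and leaves its other values on the basis unchanged. So, as long as the values on one of the blocks $(b_1,\dots,b_r)$ and $(c_1,\dots,c_r)$ generate $Q_i$, the values on the other block can be changed at will. This uses only profinite transvections that do not involve $y$. Starting from $\pi$, we change the values on the two blocks as follows:
\[
(\mathbf q,\mathbf 1)\longrightarrow(\mathbf q,\mathbf q')\longrightarrow(\mathbf q',\mathbf q')\longrightarrow(\mathbf q',\mathbf 1).
\]
This yields a finite product $\alpha_h$ of profinite transvections such that $\pi(\alpha_h(x))=h\pi(x)h^{-1}$ for all $x\in\wh B$. Choose $G^*$ to contain $\alpha_h$ for every $h\in\Sigma$.

Let $\Gamma$ be the set of pairs $(g,h)\in G^*\times H$ such that $\pi(gxg^{-1})=h\pi(x)h^{-1}$ for all $x$ near $1$. It is a subgroup. If $(1,h)\in\Gamma$, then $h$ has open centralizer, because $\pi$ is open. In a group of the class $\cS$ this forces $h=1$ \cite[Theorem 4.8]{BEW}. So $\Gamma$ is the graph of a homomorphism from a subgroup $O$ of $G^*$ to $H$. The group $O$ contains $\wh A$, where the homomorphism equals $\pi$. Hence $O$ is open, and the homomorphism is continuous and open. Its image contains $Q$ and $\Sigma$, so it is onto.
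\end{proof}

The next proposition supplies the remaining assertion of the Main Theorem.

\begin{proposition}[number of isomorphism classes]
The groups $G^*$ of Lemma~\ref{lem:adjoin} fall into $2^{\aleph_0}$ isomorphism classes of topological groups.
\end{proposition}

\begin{proof}
There are at most $2^{\aleph_0}$ finite sets of profinite transvections. For the lower bound we define an invariant. If $V$ is a compact open subgroup of $G^*$, then the continuous homomorphisms $V\to\QQ_p$ form a finite-dimensional vector space, on which $N_{G^*}(V)/V$ acts. Let $\mathrm{Tr}(G^*)\subseteq\QQ_p$ be the set of all traces that occur in these actions. It depends only on the isomorphism class of $G^*$. It is countable, because $G^*$ is second countable.

Fix an admissible group $A$ of rank $r\ge3$, with letters $b,c,y$. Given $\lambda\in\ZZ_p$, choose $u\in\overline{\langle c\rangle}$ with image $\lambda$ in $\ZZ_p$, and choose $G^*$ containing $\rho(b,u)$. For $V=\wh A$, the element $\rho(b,u)\rho(c,b)$ has trace $r+\lambda$. So the countable sets $\mathrm{Tr}(G^*)$ cover $\ZZ_p$, and there must be $2^{\aleph_0}$ distinct ones.
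\end{proof}

We do not know whether $G$ is compactly presented. Nor does our method decide whether every group in $\cS$ has a non-trivial contraction group; see \cite[Section 5]{CM}. By Proposition~\ref{prop:con}, a counterexample with an open subgroup $\wh F$ would be one in which every element normalizes a compact open subgroup.

\end{document}
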